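\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmcite}{Theorem}
\renewcommand{\thethmcite}{\Alph{thmcite}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\H}{\mathbb H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Y}{\Upsilon_{\mathrm N}}
\newcommand{\sln}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\bm\epsilon}
\newcommand{\one}{\mathbf 1}

\title[Integrability of the $\sln_n$ boundary Toda CFT]{Integrability of the $\sln_n$ boundary Toda conformal field theory: the three-point structure constant with Neumann boundary conditions}
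\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the three-point function of boundary fields in the probabilistic $\sln_n$ Toda conformal field theory with Neumann boundary conditions, when one weight is semi-degenerate. The result holds for every $n$ and every coupling constant $\gamma\in(0,\sqrt2)$. It is a finite product of double Gamma functions with periods $1$ and $\gamma^2$, and is the boundary counterpart of the Fateev--Litvinov formula. For $n\geq3$ it does not seem to have been predicted. The proof derives a single shift equation from a two-variable BPZ system. The usual second shift equation is replaced by growth estimates for eigenstates of the Hamiltonian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Boundary Toda CFT and its structure constants}

\subsubsection{From Liouville theory to Toda theories}
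In the bootstrap approach to two-dimensional conformal field theory (CFT)~\cite{BPZ}, all correlation functions are built from a few basic ones, the \emph{structure constants}. For Liouville theory these have been derived from the probabilistic definition of~\cite{DKRV,HRV}. The DOZZ formula for the sphere was proved in~\cite{KRV}. On the half-plane, the boundary reflection coefficient and three-point function were predicted in~\cite{FZZ,PT}. They were established in~\cite{RZ} without bulk potential and in~\cite{ARSZ} in general, and they are inputs of the boundary bootstrap~\cite{GRW}.

Toda theories are the higher-rank versions of Liouville theory, and were constructed on the sphere in~\cite{CRV}. For $\sln_n$, Fateev and Litvinov~\cite{FL} proposed a product formula for the sphere three-point function with one semi-degenerate weight. Cercl\'e~\cite{Cer} proved it for $n=3$ and $\gamma\in[1,\sqrt2)$.

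\subsubsection{Toda theories with a boundary}
Much less is known when there is a boundary. The physics literature provides reflection amplitudes~\cite{Fa,AKR} and, for another class of boundary conditions, bulk one-point functions~\cite{FR}. Cercl\'e and Huguenin constructed the boundary theory probabilistically~\cite{CH0}. For $\sln_3$ they studied its Ward identities~\cite{CH1}, singular vectors and BPZ equations~\cite{CH2}. Their stated goal is to compute two structure constants with a semi-degenerate insertion: the boundary three-point function and the bulk-boundary correlator. They point out that no expression had been predicted for either.

We compute the first of these, in every rank, for \emph{Neumann boundary conditions}. This means that the bulk potential $\sum_i\mu_ie^{\gamma\ps{e_i,\Phi}}$ is present and the boundary cosmological constants vanish. The choice is a distinguished one. For $n\geq3$ the works~\cite{BCDR,Fa,AKR} find only finitely many values of the boundary constants compatible with the higher conserved charges, and zero is one of them. Our proof does not use the Ward identities or the differential equations of~\cite{CH1,CH2}.

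\subsection{An exact formula for the boundary three-point function}

\subsubsection{The main statement}
Let $\mathfrak a=\{x\in\R^n:\sum_jx_j=0\}$, and let $h_j$ be the orthogonal projection on $\mathfrak a$ of the basis vector $\be_j$ of $\R^n$. The simple roots are $e_i=h_i-h_{i+1}$ and the fundamental weights are $\omega_i=h_1+\dots+h_i$, for $1\leq i<n$. The positive roots are the $h_j-h_l$ with $j<l$. We fix $\gamma\in(0,\sqrt2)$ and $\mu_1,\dots,\mu_{n-1}>0$, and set
\[
g=\frac{\gamma^2}2\in(0,1),\qquad q=\gamma+\frac2\gamma,\qquad Q=q\sum_i\omega_i.
\]
We insert boundary fields with weights $\beta,\kappa\omega_1,\beta'\in\mathfrak a$ at $0,1,\infty$. The \emph{Seiberg bounds} are
\begin{equation}\label{eq:seiberg}
\ps{Q-\beta,e_i}>0,\quad\ps{Q-\beta',e_i}>0,\quad\kappa<q,\quad s_i:=\frac{\ps{\beta+\kappa\omega_1+\beta'-2Q,\omega_i}}{2\gamma}>0
\end{equation}
for all $i$. Under these bounds the structure constant of~\cite{CH0}, after integration of the zero mode $c$ against $\prod_id\ps{e_i,c}$, is
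\begin{equation}\label{eq:defC}
\mc C(\beta,\kappa,\beta')=\prod_{i=1}^{n-1}\frac{\Gamma(s_i)}{\gamma\mu_i^{s_i}}\;\E\left[\prod_{i=1}^{n-1}\left(\int_\H\frac{|x|_+^{\gamma\ps{\beta+\kappa\omega_1+\beta'-2Q,e_i}}}{|x|^{\gamma\ps{\beta,e_i}}|x-1|^{\gamma\kappa\delta_{i,1}}}M_i(d^2x)\right)^{-s_i}\right].
\end{equation}
Here $|x|_+=\max(|x|,1)$, and the $M_i$ are the correlated Gaussian multiplicative chaos (GMC) measures recalled in Section~\ref{sec:back}.

The answer involves one special function. For $0<\Re x<1+g$ set
\begin{equation}\label{eq:defY}
\log\Y(x)=\int_0^\infty\left(\frac{(x-\frac{1+g}2)^2}{2g}e^{-t}-\frac{e^{-xt}+e^{-(1+g-x)t}-2e^{-\frac{1+g}2t}}{(1-e^{-t})(1-e^{-2gt})}\right)\frac{dt}t.
\end{equation}
Up to a constant factor, $1/\Y(x)$ equals $\Gamma_2(x\,|\,1,2g)\,\Gamma_2(1+g-x\,|\,1,2g)$, where $\Gamma_2$ is the Barnes double Gamma function. Hence $\Y$ is entire, with a simple zero at $0$. The function $\Upsilon$ of the DOZZ formula corresponds to the periods $(1,g)$ instead of $(1,2g)$.

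\begin{theorem}\label{thm:main}
Let $n\geq2$ and $\gamma\in(0,\sqrt2)$, and set $\mathfrak c=\pi g^2\,\Gamma(g)/\Gamma(1-g)$. Under the bounds~\eqref{eq:seiberg},
\[
\mc C(\beta,\kappa,\beta')=\prod_{i=1}^{n-1}\frac{\gamma\Y'(0)}{(\mathfrak c\mu_i)^{s_i}}\cdot
\frac{\Y\big(\frac{\gamma\kappa}2\big)\displaystyle\prod_{e>0}\Y\big(\tfrac\gamma2\ps{Q-\beta,e}\big)\Y\big(\tfrac\gamma2\ps{Q-\beta',e}\big)}
{\displaystyle\prod_{j,l=1}^n\Y\Big(\tfrac\gamma2\big(\tfrac\kappa n+\ps{Q-\beta,h_j}+\ps{Q-\beta',h_l}\big)\Big)},
\]
where $e$ runs over the positive roots.
\end{theorem}

The case of the weight $\kappa\omega_{n-1}$ follows from the symmetry of the Dynkin diagram.

\subsubsection{Some implications}
The denominator is symmetric in the $h_j$, so we obtain at once the reflection relations of the boundary fields.

\begin{corollary}\label{cor:refl}
The function $\mc C$ extends meromorphically to all complex weights. The quotient $\mc C(\beta,\kappa,\beta')/A(\beta)$, with
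\[
A(\beta)=\prod_i(\mathfrak c\mu_i)^{\ps{Q-\beta,\omega_i}/2\gamma}\prod_{e>0}\Y\big(\tfrac\gamma2\ps{Q-\beta,e}\big),
\]
is invariant under $\beta\mapsto Q+w(\beta-Q)$ for every $w$ in the Weyl group.
\end{corollary}

For a simple reflection the resulting coefficient is the Liouville one, see Subsection~\ref{sub:const}. Thus the Neumann reflection amplitudes predicted by Ahn, Kim and Rim~\cite{AKR} are indeed those of $\mc C$. For $n=2$ the theorem says that the Ponsot--Teschner integral~\cite{PT} reduces to a product when the boundary cosmological constants vanish. Finally, as $g\to0$ the function $1/\Y(2gx)$ behaves like $\Gamma(x)$ up to elementary factors. The formula can therefore be read as a deformation of Stade's integral of two $GL_n$ Whittaker functions~\cite{Sta}.

\subsection{Method of proof and perspectives}

\subsubsection{One shift equation instead of two}
The method of Teschner~\cite{Tes}, followed in~\cite{KRV,Cer,ARSZ}, derives two shift equations with incommensurable periods from the degenerate weights $-\gamma\omega_1$ and $-\frac2\gamma\omega_1$. It does not apply directly here, because the condition of~\cite{CH2} under which the boundary field of weight $-\gamma\omega_1$ obeys a BPZ equation fails between two Neumann boundaries. Let $R$ be the quotient of $\mc C$ by the proposed formula. We proceed in three steps.

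\begin{enumerate}
\item We insert the \emph{bulk} field of weight $-\gamma\omega_1$. The correlation function solves a hypergeometric equation of order $n$ in which $z\partial_z$ is replaced by a Dunkl operator. Together with the Neumann condition, this shows that $R$ is periodic along the lines $(\beta-z\omega_1,\kappa,\beta'+z\omega_1)$.
\item On an open family of such lines, $R$ extends to a whole vertical strip with exponential type $O(\kappa)$. So $R$ is a trigonometric polynomial in $z$. This property extends analytically to small $\kappa$, where it forces $R$ to be constant in $z$.
\item The first-order behaviour of $\mc C$ at a wall of the Weyl chamber does not depend on the other weights or on $n$. This carries the information from one direction to all the others.
\end{enumerate}
One number depending only on $\gamma$ is left, and we read it off from the Liouville theorem of~\cite{ARSZ}. The three steps never leave the Seiberg bounds, and use only the leading term of each operator product expansion.

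Several ingredients have precedents. Bulk degenerate fields are used to produce boundary shift equations in~\cite{FZZ,PT}. Our integration by parts combines Aomoto's method~\cite{Aom}, the Miura transformation~\cite{FLu} and the weight functions of~\cite{SV}. The resulting system is a relative of those for Jack hypergeometric series~\cite{Kan,CS,Liu}. The construction of eigenstates from the resolvent follows~\cite{GKRV}. The reduction to rank one near a wall is the physical picture of~\cite{AKR}.

\subsubsection{Perspectives}
We do not treat nonzero boundary cosmological constants. The bulk-boundary correlator also remains open. Step (2) moves two generic weights in opposite directions, and that correlator has only one.

\section{Background and preliminary results}\label{sec:back}

We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. The total mass of a measure $\mc M$ is $|\mc M|$.

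\subsection{The probabilistic setting}

\subsubsection{Free field and chaos measures}
Let $X$ be the $\mathfrak a$-valued Gaussian free field (GFF) on $\H$ with $\E[\ps{a,X(x)}\ps{b,X(y)}]=\ps{a,b}G(x,y)$, where
\[
G(x,y)=-\log|x-y|-\log|x-\bar y|+2\log|x|_++2\log|y|_+.
\]
Set $M_i(d^2x)=\lim_{\eps\to0}\eps^{\gamma^2}e^{\gamma\ps{e_i,X_\eps(x)}}d^2x$, where $X_\eps$ is the circle average. We use the following standard facts~\cite{RV,HRV}. The measure $M_i$ has no atoms and does not charge $\R$. The mass of a disc has negative moments of all orders. The integrals in~\eqref{eq:defC} are almost surely finite.

For $\frac12<p<\min(1,\frac1{2g})$ put
\[
\zeta_p=(2+2g)p-4gp^2=1+(2p-1)(1-2gp)>1.
\]
In a bounded region, the mass of a Whitney square of side $\delta$ has $p$-th moment $O(\delta^{\zeta_p})$. Summing over Whitney squares gives, locally uniformly in $t\in\R$,
\begin{equation}\label{eq:moment}
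\E\big[M_i(B(t,\delta)\cap\H)^p\big]\lesssim\delta^{\zeta_p},\qquad\delta\leq1.
\end{equation}

\subsubsection{Coordinates on the Seiberg domain}
Choose $u,v\in\R^n$ such that
\[
\tfrac\gamma2(Q-\beta)=\sum_ju_jh_j,\qquad\tfrac\gamma2(Q-\beta')=\sum_jv_jh_j,\qquad k:=\frac{\gamma\kappa}2=\sum_j(u_j+v_j).
\]
Then $2gs_i=\sum_{j>i}(u_j+v_j)$. We write $\bm s=\sum_{i=1}^{n-1}s_ie_i$. The bounds~\eqref{eq:seiberg} describe the convex set
\[
\mc S_n=\{u_1>\dots>u_n,\quad v_1>\dots>v_n,\quad u_n+v_n>0,\quad k<1+g\}.
\]
The measures integrated in~\eqref{eq:defC} are
\begin{equation}\label{eq:measures}
\mc M_i(d^2x)=\min\big(|x|^{2(u_i-u_{i+1})},|x|^{-2(v_i-v_{i+1})}\big)\Big(\frac{|x-1|}{|x|_+}\Big)^{-2k\delta_{i,1}}\frac{M_i(d^2x)}{|x|^{2+2g}}.
\end{equation}
We set
\begin{align*}
Z_n(u,v)&=\prod_i\Gamma(s_i)\;\E\Big[\prod_i|\mc M_i|^{-s_i}\Big],\\
\mathfrak Z_n(u,v)&=\big(2g\Y'(0)\big)^{n-1}\,\frac{\Y(k)\prod_{j<l}\Y(u_j-u_l)\Y(v_j-v_l)}{\prod_{j,l}\Y(u_j+v_l)},
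\end{align*}
and from now on $R_n=Z_n/\mathfrak Z_n$. Theorem~\ref{thm:main} says that $R_n=\mathfrak c^{-\sum_is_i}$. The law of $X$ is invariant under $x\mapsto1/\bar x$, so $Z_n(u,v)=Z_n(v,u)$.

\begin{lemma}\label{lem:analytic}
The function $R_n$ is positive and real analytic on $\mc S_n$.
\end{lemma}
\begin{proof}
This is the argument of~\cite{KRV}, which does not depend on the rank. Define $Z^{(m)}$ by removing from $\H$ the half-discs of radius $e^{-m}$ around $0$, $1$ and $\infty$. By Girsanov's theorem the three singularities are produced by normalized exponentials of semicircle averages of $X$, at any radius at most $e^{-m}$. So $Z^{(m)}$ is holomorphic in the weights. If their imaginary parts are at most $\eta$, then $|Z^{(m+1)}-Z^{(m)}|\lesssim e^{C\eta^2m}e^{-cm}$. The first factor comes from the moduli of the exponentials. The second comes from a small positive moment of the masses of the three half-annuli, combined with the negative moments. For small $\eta$ the series converges.
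\end{proof}

\subsection{The special function}
Set $\ell(x)=\Gamma(x)/\Gamma(1-g-x)$.

\begin{lemma}\label{lem:Y}
We have $\Y(x+2g)=\ell(x)\Y(x)$. For $\alpha,\alpha'$ in a compact subset of $(0,1+g)$ and $y\in\R$, we have $|\Y(\alpha+\ii y)/\Y(\alpha'+\ii y)|\leq(2+|y|)^C$.
\end{lemma}
\begin{proof}
For $0<x<1-g$, the definition gives
\[
\log\frac{\Y(x+2g)}{\Y(x)}=\int_0^\infty\Big((2x-1+g)e^{-t}+\frac{e^{-xt}-e^{-(1-g-x)t}}{1-e^{-t}}\Big)\frac{dt}t.
\]
This is $\log\ell(x)$ by Malmst\'en's formula. Differentiating~\eqref{eq:defY} gives
\[
\partial_\alpha\log|\Y(\alpha+\ii y)|=\frac{2\alpha-1-g}{2g}\int_0^\infty(1-\cos yt)e^{-t}\frac{dt}t+O(1)=O(\log(2+|y|)).\qedhere
\]
\end{proof}

\subsection{The input from Liouville theory}
For $n=2$ the model is Liouville theory with coupling constant $2b$, where $b=\sqrt g$. By~\cite[Theorem 1.1]{ARSZ} its boundary three-point function is the Ponsot--Teschner function. That function is meromorphic and obeys a reflection relation~\cite[Section 3]{PT} with the coefficient of~\cite{FZZ}. Letting the boundary cosmological constants tend to zero gives the following statement.

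\begin{thmcite}[\cite{ARSZ,PT,FZZ}]\label{thm:A}
View $Z_2$ as a function of $x=u_1-u_2$, for fixed generic $k$ and $v_1-v_2$. It extends meromorphically to $\C$, and
\[
\frac{Z_2(x)}{Z_2(-x)}=\Big(\frac{\pi b^{2-2g}\Gamma(g)}{\Gamma(1-g)}\Big)^{\frac x{2g}}\frac{\Gamma_b(-x/b)}{\Gamma_b(x/b)}\,S_b\Big(\frac{g+x}{2b}\Big)S_b\Big(\frac{1+g+x}{2b}\Big)^2S_b\Big(\frac{2+g+x}{2b}\Big).
\]
\end{thmcite}

Here $\Gamma_b$ and $S_b$ are the double Gamma and double sine functions with periods $b$ and $1/b$. They satisfy
\begin{equation}\label{eq:Gb}
\Gamma_b(y+b)=\sqrt{2\pi}\,b^{by-\frac12}\,\Gamma_b(y)/\Gamma(by),\qquad S_b(y+b)=2\sin(\pi by)S_b(y).
\end{equation}

\section{A BPZ system and the shift equation}\label{sec:BPZ}

The goal of this section is the following statement.

\begin{proposition}\label{prop:shift}
If $(u,v)$ and $(u+2g\be_1,v)$ belong to $\mc S_n$, then
\[
R_n(u+2g\be_1,v)=R_n(u,v+2g\be_1).
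\]
\end{proposition}

We fix such a pair $(u,v)$. In this section and in the appendix, $k$ denotes $2g+\sum_j(u_j+v_j)$, and $2gs_i=\sum_{j>i}(u_j+v_j)$ for $0\leq i\leq n$.

\subsection{The degenerate insertion and the loop equations}

\subsubsection{The correlation function}
Let $\bar{\mc M}_i=\bar w_iM_i$ be the measure~\eqref{eq:measures} with this value of $k$. For $z\in\overline\H$ multiply it by $(|x-z||x-\bar z|/|x|_+^2)^{2g\delta_{i,1}}$. The result can be written
\begin{equation}\label{eq:Mz}
\mc M_i^z=w_i\,|x|_+^{4g\ps{e_i,\bm s}}M_i,\qquad w_i=|x|^{2(u_i-u_{i+1}-1-g)}\Big(\frac{|x-z|^{2g}|x-\bar z|^{2g}}{|x-1|^{2k}}\Big)^{\delta_{i,1}}.
\end{equation}
For a functional $\Theta$ of the measures $N_i=\mu_i\mc M_i^z$ we put
\[
\ps\Theta=\int_{\R_+^{n-1}}\E\big[\Theta\,e^{-\sum_i|N_i|}\big]\prod_i\mu_i^{s_i-1}d\mu_i,\qquad F(z)=F_{u,v}(z)=\ps1.
\]
Up to an explicit factor, $F$ is the correlation function with an additional bulk field of weight $-\gamma\omega_1$ at $z$. If $\Theta$ is homogeneous of degree $m_i$ in $N_i$ for each $i$, then
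\begin{equation}\label{eq:KPZ}
\ps\Theta=\prod_i\Gamma(s_i+m_i)\,\E\Big[\Theta(\mc M^z)\prod_i|\mc M_i^z|^{-s_i-m_i}\Big],\qquad\ps{|N_i|\Theta}=(s_i+m_i)\ps\Theta.
\end{equation}
Dominated convergence and the inversion $x\mapsto1/\bar x$ give
\begin{equation}\label{eq:Flimits}
\lim_{z\to0}F_{u,v}(z)=Z_n(u+2g\be_1,v),\qquad F_{u,v}(1/\bar z)=|z|^{4gs_1}F_{v,u}(z).
\end{equation}

\subsubsection{Statistics}
We organize the computations as for a Coulomb gas. A \emph{configuration} is a finite set of points of $\H$ in general position, each with a colour in $\{1,\dots,n-1\}$. A \emph{statistic} $S$ is a function of the configuration which is a finite sum of terms $\sum h(y_1,\dots,y_m)$. In each term the sum runs over distinct points with prescribed colours $i_1,\dots,i_m$. The kernels $h$, symmetrized in the variables of equal colour, are determined by $S$, as one sees by evaluating $S$ on configurations of increasing size. When they are integrable, we define $[S]$ as the sum of the terms
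\[
(-1)^m\Big\langle\int h(y_1,\dots,y_m)\prod_lN_{i_l}(d^2y_l)\Big\rangle.
\]
Thus an identity which holds for all configurations can be put inside $[\,\cdot\,]$.

Let $z\in\H$, $z_1=z$ and $z_2=\bar z$. For $1\leq j<n$ let $\mc X_j\subset\C$ consist of the points of colour $j$ and their complex conjugates. Put $\mc X_0=\{z_1,z_2,1\}$ and $\mc X_n=\emptyset$. Every point $x$ of these sets has charge $c_x=g$, except that the point $1$ has charge $-k$. By~\eqref{eq:KPZ},
\begin{equation}\label{eq:count}
[\#\mc X_j\cdot S]=-2s_j[S],\qquad1\leq j\leq n.
\end{equation}
We write $\vartheta_x=x\partial_x$ and
\[
K(w,x)=\frac w{w-x},\qquad J_j(w)=\sum_{x\in\mc X_j\setminus\{w\}}c_xK(w,x).
\]
For $x\in\mc X_j$ with $1\leq j<n$ we define the operator
\[
\nabla_x=\vartheta_x+u_j-u_{j+1}-g+J_{j-1}(x)+J_{j+1}(x)-2J_j(x).
\]
A \emph{chain} is a function of one of the two forms
\begin{align*}
&\big(K(z_a,x_1)-K(z_a,1)\big)K(x_1,x_2)\cdots K(x_{m-1},x_m),&&a\in\{1,2\},\ 1\leq m<n,\\
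&K(x_i,x_{i+1})\cdots K(x_{m-1},x_m),&&2\leq i\leq m<n.
\end{align*}

\begin{lemma}\label{lem:loop}
Let $H$ be a chain and $x_j$ one of its variables. Then $[\sum\nabla_{x_j}H]=0$, where each variable $x_l$ is summed over $\mc X_l$.
\end{lemma}

\begin{proof}
\emph{Smooth functions.} First replace $H$ by a bounded smooth function $h$, with bounded derivatives in $x_j$. Assume that $h$ vanishes unless $x_j$ lies in a compact subset of $\C^*$, which avoids $\mc X_0$ if $j=1$.

Restrict the measures to $e^{-T}\leq|x|\leq e^T$, and for colour $1$ also to $|x-1|\geq e^{-T}$, with $T$ large. Extend $X$ to $\C$ by $X(\bar x)=X(x)$ and convolve it with a radial mollifier at scale $\eps$. The covariance becomes
\[
-L_\eps(x-y)-L_\eps(x-\bar y)+2\lambda_\eps(x)+2\lambda_\eps(y),
\]
where $L_\eps$ and $\lambda_\eps$ are smooth versions of $\log|\cdot|$ and $\log|\cdot|_+$. Replace $N_i$ by the measure whose density $\mathsf n_i$ is the Wick exponential of the mollified field $\gamma\ps{e_i,X}$ times
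\[
\mu_iw_i(x)\exp\big(-2gL_\eps(x-\bar x)+(4g\ps{e_i,\bm s}+8g)\lambda_\eps(x)\big).
\]
The kernel $k_\eps=2\partial L_\eps$ is odd, is $O(1/\max(|x|,\eps))$, and equals $1/x$ for $|x|>2\eps$. Put $\tilde k(x,y)=k_\eps(x-y)+k_\eps(x-\bar y)$. For $\Theta=\prod_{l\neq j}\mathsf n_l(x_l)$, the product being over the other variables of $h$, Gaussian integration by parts gives
\begin{multline*}
\partial_x\ps{\mathsf n_j(x)\Theta}=\Big\langle\mathsf n_j(x)\Theta\Big(\partial_x\log w_j-2gk_\eps(x-\bar x)\\
-g\sum_{l\neq j}\ps{e_j,e_l}\tilde k(x,x_l)+g\sum_i\ps{e_j,e_i}\int_\H\tilde k(x,y)N_i(d^2y)\Big)\Big\rangle.
\end{multline*}
The terms containing $\partial\lambda_\eps(x)$ cancel by~\eqref{eq:KPZ}, since their coefficient is
\[
4g\Big\langle e_j,\ \bm s+e_j+\sum_{l\neq j}e_l-\sum_i|N_i|e_i\Big\rangle.
\]
Multiply by $xh$ and integrate all variables over $\C$. Integration by parts in $x=x_j$ produces no boundary term. We obtain $[\sum\nabla_{x_j}h]=0$ with $k_\eps$ in place of the Cauchy kernel.

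Two points $x,x'\in\mc X_j$, including the case $x'=\bar x$, contribute through the symmetrized kernel $(xh(x)-x'h(x'))k_\eps(x-x')$. This kernel is uniformly bounded. The only unbounded kernels involve two adjacent colours, and they are uniformly integrable by Lemma~\ref{lem:density}. By~\eqref{eq:KPZ}, the convergence of the GMC measures and the negative moments, we may let $\eps\to0$ and then $T\to\infty$.

\emph{Chains.} We use the metric $d(x,y)=|x-y|/(|x|+|y|)$ on $\C^*$. Let $\chi$ be smooth, compactly supported and equal to $1$ near $0$. Define $H_\delta$ by multiplying $H$ by the following cutoffs: $\chi(\delta/d(x_l,x_{l+1}))$ for each link, $\chi(\delta|x_j|+\delta/|x_j|)$, and, for chains of the first form, $\chi(\delta/d(x_1,y))$ for $y\in\mc X_0$. The first step applies to $H_\delta$.

Uniformly in $\delta$, a regularized link $K_\delta$ satisfies, in either of its variables,
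\[
|K_\delta(x,y)|\lesssim\frac1{d(x,y)},\qquad|K_\delta(x,y)-K_\delta(x',y)|\lesssim\frac{d(x,x')}{d(x,y)d(x',y)}.
\]
The regularized first factor of a chain of the first form satisfies the same bounds, with $d(\cdot,y)$ replaced by the distance to $\{z_1,z_2\}$. Its first bound has an extra factor $d(x,1)$. The cutoff at $0$ and $\infty$ is uniformly Lipschitz for $d$.

Each kernel of $\sum\nabla_{x_j}H_\delta$ involves the variables of $H$ and at most one more point. For a second point of $\mc X_j$ the symmetrized kernel is a multiple of
\[
H_\delta(x')+K(x,x')\big(H_\delta(x)-H_\delta(x')\big).
\]
Hence each link gives at most two inverse distances. It remains to follow the link between colours $1$ and $2$. If it gives two inverse distances, or if it is present and colour $2$ is repeated, then the factor $d(x_1,1)$ is present too. If colour $1$ is repeated we use $d(x_1,1)\leq d(x_2,1)+d(x_1,x_2)$. So every kernel is bounded by a sum of functions of the types (I) and (II) of Lemma~\ref{lem:types}. We conclude by dominated convergence.
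\end{proof}

\subsection{The differential equations}
Write $\vartheta_a=\vartheta_{z_a}$. We define a Dunkl operator on pairs of functions $W=(W_1,W_2)$ by
\[
(\mc DW)_a=\vartheta_aW_a-gK(z_a,z_{a'})(W_a-W_{a'}),\qquad\{a,a'\}=\{1,2\}.
\]
We also set $\Pi_j(\xi)=\prod_{l>j}(\xi+u_l)$ and $\Pi_\infty(\xi)=\prod_{l=1}^n(\xi-v_l)$.

\begin{proposition}\label{prop:BPZ}
Let $\mathsf G=|z|^{-2u_1}|1-z|^{2(k-1-g)}$ and $U=\mathsf GF$. In the sense of distributions on $\H$,
\begin{equation}\label{eq:BPZ}
\Pi_0(\mc D)(U,U)=\Pi_\infty(\mc D)(z_1U,z_2U).
\end{equation}
\end{proposition}

\begin{proof}
\emph{An algebraic identity.} Fix a configuration and a variable $\xi$. Put $\psi_n=1$ and, for $0\leq j<n$,
\[
\psi_j(w)=\Pi_j(\xi)+\sum_{x\in\mc X_j\setminus\{w\}}c_xK(w,x)\psi_{j+1}(x).
\]
For $1\leq j\leq n$ consider the rational function of $w$
\[
E_j(w)=\big(\xi+u_j+J_{j-1}(w)-J_j(w)-(1+g)\vartheta_w\big)\psi_j(w)-\psi_{j-1}(w).
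\]
We have $E_n=0$. Each $E_j$ vanishes at $0$, is finite at $\infty$, and has no pole on $\mc X_{j-1}$. At a point $x\in\mc X_{j-1}$ of charge $g$ its value is
\begin{equation}\label{eq:Evalue}
E_j(x)=\big(\xi+u_j+J_{j-1}(x)-J_j(x)-\vartheta_x\big)\psi_j(x)-\psi_{j-1}(x).
\end{equation}
We have $\vartheta_xK(w,x)=-\vartheta_wK(w,x)=K(w,x)^2-K(w,x)$. So near $x\in\mc X_j$, up to a function regular at $w=x$, the function $E_j(w)/g$ equals
\[
\psi_{j+1}(x)\vartheta_xK(w,x)+K(w,x)\Big(\big(\xi+u_j-g+J_{j-1}(x)-J_j(x)\big)\psi_{j+1}(x)-\psi_j(x)\Big).
\]
Comparing this with~\eqref{eq:Evalue} for $E_{j+1}(x)$, we find
\begin{equation}\label{eq:recursion}
E_j(w)=g\sum_{x\in\mc X_j}\Big(K(w,x)E_{j+1}(x)+\nabla_x\big(K(w,x)\psi_{j+1}(x)\big)\Big).
\end{equation}
Indeed both sides have the same polar parts, vanish at $0$ and are finite at $\infty$.

\emph{Taking expectations.} We iterate~\eqref{eq:recursion}. It shows that $E_j(\infty)$ for $j\geq2$, and $E_1(z_a)-K(z_a,1)E_1(\infty)$, are linear combinations of the statistics of Lemma~\ref{lem:loop}. Their brackets therefore vanish. By~\eqref{eq:count}, and since $J_0(\infty)=-2gs_0$, we may replace $J_{j-1}(\infty)-J_j(\infty)$ by $-(u_j+v_j)$ inside a bracket. The first relations then give $[\psi_1(\infty)]=\prod_{j\geq2}(\xi-v_j)F$.

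Put $f_a=[\psi_1(z_a)]$, which is a polynomial in $\xi$. Differentiating~\eqref{eq:Mz} gives
\[
\vartheta_af_a=\big[J_1(z_a)\psi_1(z_a)+(\vartheta\psi_1)(z_a)\big].
\]
To justify this, note that all the kernels are of type (II) in Lemma~\ref{lem:types}, locally uniformly in $z$. So the integrands defining $f_a$ are absolutely continuous on almost every line, and Fubini's theorem applies.

In $E_1(z_1)-K(z_1,1)E_1(\infty)$ the two terms containing $\psi_1(1)$ cancel. By~\eqref{eq:Evalue}, the vanishing of its bracket reads
\[
(\xi+u_1-\vartheta_1)f_1+gK(z_1,z_2)(f_1-f_2)+\frac{z_1\big((k-g)f_1-gf_2\big)}{1-z_1}=\frac{\Pi_0(\xi)-z_1\Pi_\infty(\xi)}{1-z_1}F.
\]
The same holds with the indices of $z_a$, $\vartheta_a$ and $f_a$ exchanged. In terms of $W_a=(1-z_a)\mathsf Gf_a$ these two equations are
\[
(\xi-\mc D)W=\Pi_0(\xi)(U,U)-\Pi_\infty(\xi)(z_1U,z_2U).
\]
Apply $\mc D^m$ to the coefficient of $\xi^m$ and sum over $m$. The left-hand side telescopes to zero, which gives~\eqref{eq:BPZ}.
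\end{proof}

\subsection{From the differential equations to the shift equation}

\subsubsection{Regular singularities}
We now treat $z_1$ and $z_2$ as independent variables. We also use the coordinates $z_1=re^{\ii\theta}$, $z_2=re^{-\ii\theta}$. Let $K=K(z_1,z_2)$. Since $K(z_2,z_1)=1-K$ and $z_2K=z_1(K-1)$, the $a$-th component of~\eqref{eq:BPZ} has the form
\[
\vartheta_a^nU=\sum_{i+j<n}c^{(a)}_{ij}\vartheta_1^i\vartheta_2^jU.
\]
Here $c^{(a)}_{ij}$ is a polynomial in $K$ and $(1-z_a)^{-1}$, of degree at most $n-i-j$ in $K$. By induction on the total order, the vector $\bm U=(\vartheta_1^i\vartheta_2^jU)_{0\leq i,j<n}$ solves a system $\vartheta_a\bm U=B_a\bm U$. The matrices $B_a$ are polynomials in $K$, $(1-z_1)^{-1}$ and $(1-z_2)^{-1}$. If the entry $(i,j)$ of $\bm U$ is multiplied by $K^{-i-j}$, the new matrices have at most simple poles on $z_1=z_2$.

Hence $U$ is real analytic, and continues analytically along any path avoiding $z_a\in\{0,1,\infty\}$ and $z_1=z_2$. In particular it is holomorphic on $\{\Im z_1>0>\Im z_2\}$. Its determinations span a space of dimension at most $n^2$. They have moderate growth along $z_a=0$, $z_a=\infty$, $r=0$ and $\theta\in\pi\Z$, including at the crossings $(z_1,1/z_2)=(0,0)$ and $(r,\theta)=(0,0),(0,\pi)$. At such points $U$ is therefore a finite sum of holomorphic functions multiplied by complex powers and logarithms of the local equations of the divisors~\cite[Chapter II]{Del}. The same holds for any solution of~\eqref{eq:BPZ}.

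By continuity it suffices to prove Proposition~\ref{prop:shift} for \emph{generic} $(u,v)$. By this we mean that no nontrivial integer combination of the $u_i-u_{i+1}$, or of the $v_i-v_{i+1}$, lies in $\Z+g\Z$.

\subsubsection{The Neumann condition}
\begin{lemma}\label{lem:origin}
For generic $(u,v)$ we have, as $z_1\to0$,
\[
U=\sum_{j=1}^n(-z_1)^{-u_j}\big(\phi_j(z_2)+O(z_1)\big),
\]
where each bracket is holomorphic at $z_1=0$. The function $(-z_2)^{u_1}\phi_1(z_2)$ is holomorphic at $0$, with value $Z_n(u+2g\be_1,v)$.
\end{lemma}

\begin{proof}
Expand $U$ at $r=0$ and group the exponents of $r$ into classes modulo $\Z$. Each class gives a solution of~\eqref{eq:BPZ}. Its lowest term $V$, logarithms included, solves $\Pi_0(\mc D)(V,V)=0$. By the reduction above, this equation has at most $n^2$ independent local solutions.

We can list them. The functions $(z_1z_2)^{-u_j}$ are solutions. For $i<j$, a direct computation shows that $V=r^{g-u_i-u_j}y(\theta)$ solves $(\mc D+u_i)(\mc D+u_j)(V,V)=0$ exactly when
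\begin{equation}\label{eq:gegen}
y''-2g\cot\theta\;y'+\big((u_i-u_j)^2-g^2\big)y=0.
\end{equation}
This gives $n+2\binom n2=n^2$ solutions. The degrees $-2u_j$ and $g-u_i-u_j$ are distinct modulo $\Z$.

We claim that solutions of the second kind do not occur in $U$. The exponents of~\eqref{eq:gegen} at $\theta=0$ are $0$ and $1+2g$. By Lemma~\ref{lem:boundary}, for each small $r>0$,
\[
F(re^{2\ii\theta})-4F(re^{\ii\theta})+3F(r)=o(\theta^{1+2g}).
\]
So the expansion of $F$ at $\theta=0$ has no term $\theta^{1+2g}$ if $g\neq\frac12$, and no term $\theta^2\log\theta$ if $g=\frac12$. By the double expansion at $(r,\theta)=(0,0)$, the same is true for each power of $r$. Now $\mathsf G$ is $r^{-2u_1}$ times an analytic function equal to $1$ at $r=0$. Hence $y$ has no such term either, and so it is even and analytic at $0$. The same argument applies at $\pi$.

Thus $y$ is an entire function of $\cos\theta$. In that variable~\eqref{eq:gegen} has a regular singularity at infinity, so $y$ is a polynomial. If $y\neq0$, its degree $m$ satisfies $(m-g)^2=(u_i-u_j)^2$. This contradicts genericity and proves the claim.

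Therefore $U=\sum_jU^{(j)}$, where $U^{(j)}$ is zero or has lowest term $C_j(z_1z_2)^{-u_j}$. A solution in this class is determined by $C_j$, since the class contains no other admissible degree. It follows that $V_j=(z_1z_2)^{u_j}U^{(j)}$ has no monodromy near the origin, and so it is meromorphic there.

By the first component of~\eqref{eq:BPZ}, the lowest exponent of $U^{(j)}$ along $z_1=0$ is a root of $\Pi_0$. It must be $-u_j$, so $V_j$ has no pole along $z_1=0$. As $z_2\to0$ we have $V_j\to C_j$ uniformly on $|z_1/z_2|=\frac12$. By the maximum principle this also holds at $z_1=0$. Finally $u_1$ is the largest of the $u_j$, so $C_1=\lim_{z\to0}F(z)$. We conclude by~\eqref{eq:Flimits}.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:shift}}
On the coefficient of $(-z_1)^{-u_1}$, the operator $\mc D$ acts by $(W_1,W_2)\mapsto(-u_1W_1,(\vartheta_2-g)W_2+gW_1)$. So the second component of~\eqref{eq:BPZ} gives
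\[
(\vartheta_2+u_1)\prod_{i>1}(\vartheta_2+u_i-g)\,\phi_1=\prod_l(\vartheta_2-g-v_l)\,(z_2\phi_1).
\]
With Lemma~\ref{lem:origin} this yields
\[
\phi_1(z_2)=Z_n(u+2g\be_1,v)\,(-z_2)^{-u_1}\,{}_nF_{n-1}\left(\begin{matrix}(1-g-u_1-v_l)_{l\geq1}\\(1-g-u_1+u_i)_{i>1}\end{matrix}\;\middle|\;z_2\right).
\]
We use the classical expansion of ${}_nF_{n-1}$ at infinity. It shows that the coefficient of $(-z_1)^{-u_1}(-z_2)^{v_1+g-1}$ in the expansion of $U$ at $(z_1,z_2)=(0,\infty)$ is $Z_n(u+2g\be_1,v)\mc T(u,v)$, where
\[
\mc T(u,v)=\prod_{i>1}\frac{\Gamma(1-g-u_1+u_i)\,\Gamma(v_1-v_i)}{\Gamma(u_i+v_1)\,\Gamma(1-g-u_1-v_i)}.
\]
By~\eqref{eq:Flimits} we have $U_{v,u}(z_1,z_2)=(z_1z_2)^{g-1}U_{u,v}(1/z_2,1/z_1)$. So this coefficient is symmetric in $u$ and $v$, and
\[
\frac{Z_n(u+2g\be_1,v)}{Z_n(u,v+2g\be_1)}=\frac{\mc T(v,u)}{\mc T(u,v)}=\prod_{i>1}\frac{\ell(u_1-u_i)\,\ell(u_i+v_1)}{\ell(v_1-v_i)\,\ell(u_1+v_i)}.
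\]
By Lemma~\ref{lem:Y}, the corresponding ratio for $\mathfrak Z_n$ is the same.\qed

\section{Eigenstates of the Hamiltonian: vertical strips and walls}\label{sec:states}

We return to the convention $k=\sum_j(u_j+v_j)$. In this section we write $Z_n$ as a pairing of two generalized eigenstates, and study how these depend on their weights.

\subsection{The structure constant as a pairing}

\subsubsection{The semigroup}
In the coordinates $x=e^{-t+\ii\theta}$ we have
\[
\gamma X=B_t+\varphi_t(\theta),\qquad\varphi_t(\theta)=2\sqrt g\sum_{m\geq1}\varphi_{t,m}\frac{\cos m\theta}{\sqrt m}.
\]
Here $B$ is a two-sided Brownian motion in $\mathfrak a$ with covariance $4g|t|\,\mathrm{Id}$. The $\varphi_{\cdot,m}$ are stationary Ornstein--Uhlenbeck processes with covariance $e^{-m|t-t'|}\,\mathrm{Id}$. All these processes are independent. Let $\mathsf P$ be the law of $\varphi_0$. We have $|x|^{-2-2g}M_i=e^{\ps{e_i,B_t}}\mc Z_i(dt,d\theta)$, where $\mc Z_i$ is the stationary chaos of $\ps{e_i,\varphi}$.

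For $c\in\mathfrak a$ put $c_i=\ps{e_i,c}$, $dc=\prod_idc_i$, and
\[
\mc A_i(t)=\int_{[0,t]\times(0,\pi)}e^{\ps{e_i,c+B_s}}\mc Z_i(ds,d\theta).
\]
For a set $I$ of colours let $\mc A_I=\sum_{i\in I}\mc A_i$ and
\[
P_t^If(c,\varphi)=\E_\varphi\big[f(c+B_t,\varphi_t)e^{-\mc A_I(t)}\big],
\]
where $\E_\varphi$ is the expectation given $\varphi_0=\varphi$. We omit $I$ when it contains all colours. By reversibility $P_t=e^{-t\mathbf H}$ on $L^2(dc\otimes\mathsf P)$, for a self-adjoint operator $\mathbf H\geq0$.

Let $\sigma(\lambda)=2g\ps{\lambda,\lambda}$, extended bilinearly to complex $\lambda$. For $\nu\in\mathfrak a$ let $\mc H_\nu$ be the space with norm $\|f\|_\nu=\|e^{\ps{\nu,c}}f\|_{L^2}$. Comparison with $P_t^\emptyset$ shows that $P_t$ has norm at most $e^{\sigma(\nu)t}$ on $\mc H_\nu$.

Let $\E^\lambda$ be the expectation under which $B$ has drift $-4g\lambda$. If $\ps{\lambda,e_i}>0$ for all $i\in I$, we define
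\[
\Psi^I_\lambda(c,\varphi)=e^{-\ps{\lambda,c}}\E_\varphi^\lambda\big[e^{-\mc A_I(\infty)}\big].
\]
Girsanov's theorem gives $P_t^I\Psi_\lambda^I=e^{\sigma(\lambda)t}\Psi_\lambda^I$. Let $\one_I$ be the indicator of $\{c_j\leq0\text{ for all }j\notin I\}$, and let $\bm e=\sum_ie_i$. By the negative moments, $\one_I\Psi_\lambda^I\in\mc H_{\lambda+\delta\bm e}$ for every $\delta>0$.

\begin{lemma}\label{lem:resolvent}
For $\alpha=\Re\zeta>|\nu|$, the operator $(\mathbf H+2g\zeta^2)^{-1}$ extends to $\mc H_\nu$. It is holomorphic in $\zeta$, with norm at most $|\zeta|/\big(2g\alpha(\alpha^2-|\nu|^2)\big)$.
\end{lemma}
\begin{proof}
Suppose first that $\mathbf H=-2g\Delta_c+\mathbf N+V$, where $\mathbf N\geq0$ is the Ornstein--Uhlenbeck operator and $V\geq0$ is bounded. Conjugation by $e^{\ps{\nu,c}}$ changes only the first term, whose symbol becomes $2g(|\xi|^2+2\ii\ps{\xi,\nu}-|\nu|^2)$. With $y=\Im\zeta$,
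\begin{align*}
\Re\Big(\bar\zeta\big(|\xi|^2+2\ii\ps{\xi,\nu}-|\nu|^2+\zeta^2\big)\Big)&=\alpha(\alpha^2-|\nu|^2)+\alpha(|\xi|^2+y^2)+2y\ps{\xi,\nu}\\
&\geq\alpha(\alpha^2-|\nu|^2).
\end{align*}
The contribution of $\mathbf N+V$ is nonnegative. The same estimate holds for the adjoint, so the conjugated operator is invertible with the stated bound. On $L^2\cap\mc H_\nu$ this inverse agrees with the $L^2$ resolvent for large real $\zeta$, hence for all $\zeta$ by analyticity.

In general, $\sum_i\mc A_i(t)$ is a limit in probability of integrals $\int_0^tV(c+B_s,\varphi_s)ds$ with bounded $V\geq0$. To see this, keep $\theta$ away from $0$ and $\pi$, condition on finitely many modes, and truncate. The semigroups and resolvents then converge strongly in $L^2$, and the bound passes to the limit by Fatou's lemma.
\end{proof}

We will use Nelson's inequality~\cite{Nel} in its two-function form. If $x,x'$ are standard Gaussian vectors whose coordinate pairs are independent with correlations in $[0,\varrho]$, then $\E[f(x)f'(x')]\leq\|f\|_{L^{1+\varrho}}\|f'\|_{L^{1+\varrho}}$.

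\begin{lemma}\label{lem:defect}
Let $\eta_0=(1-e^{-1})/8$. For any random variable $D$ with values in $[0,1]$,
\begin{equation}\label{eq:hyper}
\big\|\E^\lambda_\varphi\big[|f|(c+B_1,\varphi_1)D\big]\big\|_{L^2(\mathsf P)}\leq\Big(\E^\lambda\|f(c+B_1,\cdot)\|_{L^2(\mathsf P)}^2\Big)^{\frac12}\big(\E^\lambda D\big)^{4\eta_0}.
\end{equation}
For $t\leq1$ put $D_t^I=\big|\one_I(c)-\one_I(c+B_t)e^{-\mc A_{I^c}(t)}\big|\,e^{-\mc A_I(1)}$. For $0<\eta\leq\eta_0$ and $L>0$ we have, uniformly in $t$ and locally uniformly in $\lambda$,
\begin{equation}\label{eq:defect}
\big(\E^\lambda D_t^I\big)^{4\eta_0}\lesssim e^{-L\max(0,c_1,\dots,c_{n-1})}\sum_{j\notin I}e^{\eta c_j}.
\end{equation}
\end{lemma}
\begin{proof}
For~\eqref{eq:hyper}, test against a function $f'(\varphi_0)$. Apply H\"older's inequality with exponent $2/(1+e^{-1})$ on $|ff'|$, then Nelson's inequality conditionally on $B$.

For~\eqref{eq:defect}, Gaussian tails, the bound $1-e^{-x}\leq\sqrt x$ and~\eqref{eq:moment} give $\E^\lambda D_t^I\lesssim\sum_{j\notin I}e^{c_j/2}$. We also have $\E^\lambda D_t^I\lesssim e^{-L'c_i}$ for every $i$ and every $L'\geq0$. This follows from Gaussian tails if $i\notin I$, and from negative moments if $i\in I$. It remains to take the geometric mean of the two bounds.
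\end{proof}

\subsubsection{The insertion at $1$}
Let $\lambda=\frac1{2g}\sum_ju_jh_j$ and $\lambda'=\frac1{2g}\sum_jv_jh_j$, so that $\bm s=\frac k{2g}\omega_1-\lambda-\lambda'$. In~\eqref{eq:measures} the first factor gives drifts to the two halves of $B$. The second factor shifts $\varphi_t$ by the function $\mathfrak h_t$ with modes
\[
\mathfrak h_{t,m}=\frac{k\,e^{-m|t|}}{\sqrt{gm}}\,\omega_1.
\]
Away from $t=0$ this shift follows the mean flow of the Ornstein--Uhlenbeck process. Write $Z_n=\int e^{\ps{\bm s,c}}\E[\exp(-\sum_ie^{c_i}|\mc M_i|)]dc$. The Markov property at times $\pm\tau$ and Girsanov's theorem give
\begin{equation}\label{eq:pairing}
Z_n(u,v)=e^{-\tau(\sigma(\lambda)+\sigma(\lambda'))}\,\mathfrak B_\tau(\Psi_\lambda,\Psi_{\lambda'}).
\end{equation}
Here
\[
\mathfrak B_\tau(f,f')=\int e^{\frac k{2g}\ps{\omega_1,c}}\,\E\Big[f(c+B_\tau,\varphi_\tau+\mathfrak h_\tau)f'(c+B_{-\tau},\varphi_{-\tau}+\mathfrak h_\tau)e^{-\sum_ie^{c_i}\mc W_i}\Big]dc,
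\]
and $\mc W_i=\int_{|t|\leq\tau}e^{\ps{e_i,B_t+\mathfrak h_t}}d\mc Z_i$. The form $\mathfrak B_\tau$ depends on $(u,v)$ only through $k$.

\begin{lemma}\label{lem:pairing}
Assume that $\frac k{2g}\omega_1-\nu-\nu'=\sum_it_ie_i$ with all $t_i>0$. For $0<\tau\leq\frac12$,
\[
|\mathfrak B_\tau(f,f')|\leq C\tau^{-C}\exp\Big(\frac{C_0}\tau\big(k+\textstyle\sum_it_i\big)^2\Big)\|f\|_\nu\|f'\|_{\nu'},
\]
where $C$ does not depend on $\tau$, and $C_0$ depends only on $g$ and $n$.
\end{lemma}
\begin{proof}
Use $e^{-x}\lesssim x^{-t_i}$ and the Cauchy--Schwarz inequality in $c$. Put $\mathfrak f(\varphi)=\|e^{\ps{\nu,c}}f(c,\varphi)\|_{L^2(dc)}$ and define $\mathfrak f'$ likewise. We get
\[
|\mathfrak B_\tau(f,f')|\lesssim\E\big[\mathfrak f(\varphi_\tau+\mathfrak h_\tau)\mathfrak f'(\varphi_{-\tau}+\mathfrak h_\tau)\,\Xi\big],\qquad\Xi=e^{-\ps{\nu,B_\tau}-\ps{\nu',B_{-\tau}}}\prod_i\mc W_i^{-t_i}.
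\]
We apply H\"older's inequality with exponent $\mathsf q=1+\tau/10$ on $\mathfrak f\mathfrak f'$. Set $\mathsf p=2/\mathsf q$.

\emph{The first factor.} The $m$-th modes at times $\pm\tau$ have correlation $\varrho_m=e^{-2m\tau}$, and $\mathsf p-1-\varrho_m\geq\frac12\min(1,m\tau)$. By the Cameron--Martin formula and H\"older's inequality, translation by a vector $a$ has norm at most $\exp\big(|a|^2/(2(\mathsf p-1-\varrho))\big)$ from $L^{\mathsf p}$ to $L^{1+\varrho}$ of a standard Gaussian measure. We combine this with Nelson's inequality for each mode. Since $\mathsf p\leq2$, bounds for bilinear forms on $L^{\mathsf p}\times L^{\mathsf p}$ with positive kernels tensorize, by Minkowski's inequality. Hence
\[
\E\big[(\mathfrak f\mathfrak f')^{\mathsf q}\big]\leq\exp\Big(\sum_m\frac{|\mathfrak h_{\tau,m}|^2}{\mathsf p-1-\varrho_m}\Big)\big(\|f\|_\nu\|f'\|_{\nu'}\big)^{\mathsf q}.
\]
The sum is at most $\frac{2k^2}g\sum_m\frac{e^{-2m\tau}}{m\min(1,m\tau)}\leq C_0k^2/\tau$.

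\emph{The second factor.} We need the norms of the factors of $\Xi$ in $L^{\mathsf r}$, with $\mathsf r=11(n+1)/\tau$. For the Brownian factors they are bounded. To treat $\mc W_i$, take $N\asymp1/\tau$ disjoint discs of equal radius $\asymp\tau$ in $\{e^{-\tau}<|x|<1,\ \frac\pi4<\theta<\frac{3\pi}4\}$. In the $l$-th disc write $X$ as a harmonic function $H_l$ plus an independent Dirichlet GFF. Let $S_l$ be the supremum of $-\gamma\ps{e_i,H_l}$ on the concentric disc of half the radius. The arithmetic-geometric mean inequality gives
\[
\mc W_i\gtrsim\tau^{2+2g}e^{-S}\prod_lm_l^{1/N},\qquad S=\frac1N\sum_lS_l.
\]
The $m_l$ are i.i.d., with a fixed law having all negative moments, and they are independent of $S$. Since $\mathsf r/N$ is bounded, $\prod_lm_l^{-t_i/N}$ is bounded in $L^{\mathsf r}$.

The variable $S$ has bounded mean. It is a supremum of centred Gaussian variables whose variances are $O\big(N^{-2}\sum_{l,l'}\log\frac{2N}{1+|l-l'|}\big)=O(1)$. Gaussian concentration gives $\|e^{t_iS}\|_{L^{\mathsf r}}\lesssim e^{C_0t_i^2/\tau}$.
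\end{proof}

\subsection{Continuation to a vertical strip}

\begin{proposition}\label{prop:strip}
There is a constant $C_1=C_1(g,n)$ with the following property. Let $a,a',a''>0$ with $a+a'+na''<1+g$. Put $u^\circ=a\be_1$ and $v^\circ=a'\be_1+a''\sum_j\be_j$, and let $J$ be an open interval with closure in $(-a,a')$. For every $(u,v)\in\mc S_n$ close enough to $(u^\circ,v^\circ)$, the function
\[
z\mapsto R_n(u+z\be_1,v-z\be_1)
\]
extends holomorphically to $\{\Re z\in J\}$, where it is $O\big((1+|z|)^Ce^{C_1k|\Im z|}\big)$ for some $C$.
\end{proposition}

\begin{proof}
\emph{The states.} Write $\lambda=\lambda^\perp+w\omega_1$ with $\lambda^\perp\perp\omega_1$. Along our line $\lambda^\perp$ is fixed and small, with $\ps{\lambda^\perp,e_i}>0$ for $i\geq2$. The number $w$ is $z/2g$ plus a real constant, and $x=\Re w$ stays in a fixed compact subset of $(0,\infty)$. Let $\lambda_0=\Re\lambda$ and $I=\{2,\dots,n-1\}$.

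The component of $B$ along $\omega_1$ is independent of $\mc A_I$. So $\Psi_\lambda^I=e^{-w\ps{\omega_1,c}}\Psi^I_{\lambda^\perp}$ satisfies $P_t^I\Psi_\lambda^I=e^{\sigma t}\Psi^I_\lambda$ for complex $w$ too, where $\sigma=\sigma(\lambda)$. Put $\chi=\one_I\Psi_\lambda^I$ and, for $t\leq1$,
\[
\mathsf d_t=\chi-e^{-\sigma t}P_t\chi=e^{-\sigma t}(\one_IP_t^I-P_t\one_I)\Psi_\lambda^I.
\]
Then $|\mathsf d_t|\leq e^{2gt|\Im\lambda|^2}e^{-\ps{\lambda_0,c}}\E^{\lambda_0}_\varphi[D_t^I]$. Let $\eta=\min(\eta_0,x/2)$, and set
\[
\nu_0=\lambda_0+\delta\bm e,\qquad\nu_1=\nu_0-\eta e_1.
\]
For every $\delta>0$, Lemma~\ref{lem:defect} gives $\|\chi\|_{\nu_0}\lesssim1$ and $\|\mathsf d_t\|_{\nu_1}\lesssim e^{2gt|\Im\lambda|^2}$.

We have $|x\omega_1-\eta e_1|^2=x^2|\omega_1|^2-2\eta(x-\eta)$. So for $\lambda^\perp$ and $\delta$ small enough, uniformly in $x$,
\[
|\nu_1|<x|\omega_1|\leq\Re\sqrt{|\lambda^\perp|^2+w^2|\omega_1|^2}=\Re\sqrt{\sigma/2g}.
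\]
By Lemma~\ref{lem:resolvent} we may therefore define
\begin{equation}\label{eq:poisson}
\Psi_\lambda=\frac1t\int_0^te^{-\sigma s}P_s\chi\,ds-\frac1t(\mathbf H+\sigma)^{-1}\mathsf d_t\ \in\ \mc H_{\nu_0}+\mc H_{\nu_1}.
\end{equation}
With $\nu_0$ and $\nu_1$ kept fixed, this is holomorphic in $w$ on a thin vertical strip around $\Re w=x$.

For real $w$ the right-hand side equals $\lim_{T\to\infty}\frac1t\int_T^{T+t}e^{-\sigma s}P_s\chi\,ds$. By Girsanov's theorem this is the state $\Psi_\lambda$ defined earlier. Hence~\eqref{eq:poisson} does not depend on $t$. Choosing $t=(1+|w|^2)^{-1}$ shows that its norm grows at most polynomially. The same construction applies to $\lambda'$, with parameters $x'$ and $\eta'$.

\emph{The pairing.} Along our line $k$ and $\bm s$ are constant. We have $s_i<k/2g$, and $s_1>0$ implies $x+x'<k/2g$. So for small $\delta$, Lemma~\ref{lem:pairing} applies to the four pairs of spaces, with $0<t_i\leq k/g$. By~\eqref{eq:pairing}, $Z_n$ extends holomorphically to each thin strip. Finitely many of these cover $\{\Re z\in J\}$, and the extensions agree on overlaps.

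For $y=\Im z$ and any $\tau\leq\frac12$ we obtain
\[
|Z_n|\lesssim(1+|y|)^C\tau^{-C}\exp\big(\tau y^2/g+C_0'k^2/\tau\big),
\]
with $C_0'=C_0'(g,n)$. For large $|y|$ we take $\tau=k/|y|$. Finally, $\mathfrak Z_n$ depends on $z$ only through
\[
\prod_{j>1}\frac{\Y(u_1+z-u_j)}{\Y(u_1+z+v_j)}\frac{\Y(v_1-z-v_j)}{\Y(v_1-z+u_j)}.
\]
All these arguments have real part in $(0,1+g)$. By Lemma~\ref{lem:Y}, $1/\mathfrak Z_n$ is holomorphic and polynomially bounded in the strip.
\end{proof}

\subsection{Behaviour at the walls of the Weyl chamber}

\subsubsection{Rank one}
For $n=2$ we write $c$ for $c_1$, $\mc H_\delta$ for $\mc H_{\delta e_1}$, and $\Psi^{\mathrm L}_p$ for $\Psi_{pe_1}$.

\begin{lemma}\label{lem:rankone}
There are a function $a(p)>0$ and a function $\psi_0>0$ such that, as $p\downarrow0$, we have $\Psi^{\mathrm L}_p=a(p)(\psi_0+O(p^2))$ in $\mc H_\delta$ for every small $\delta>0$.
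\end{lemma}
\begin{proof}
Let $T=P_1$ and $T_0=P_1^\emptyset$. The operator $1-T_0$ is invertible on $\mc H_\delta$ and on $\mc H_{-\delta}$. Indeed, on functions with zero $\mathsf P$-mean, $T_0$ has norm at most $e^{4g\delta^2-1}<1$. On functions of $c$ alone, the Laplace transform turns $1-T_0$ into multiplication by $1-e^{4g\zeta^2}$. The only zero of this function in $|\Re\zeta|\leq\delta$ is a double zero at $0$.

Put $\mc K=T-\one_{c\leq0}T_0$. The variable $D=|\one_{c\leq0}-e^{-\mc A_1(1)}|$ satisfies~\eqref{eq:defect} with $I=\emptyset$, by the same proof. So by~\eqref{eq:hyper}, $\mc K$ maps $\mc H_\delta$ into $\mc H_\delta\cap\mc H_{-\delta}$ when $2\delta\leq\eta_0$. For the same reason $\one_{|c|>L}\mc K\to0$ in norm on $\mc H_\delta$ as $L\to\infty$. The kernel of $\mc K$ is dominated by that of $T_0$, and $e^{-\mathbf N}$ is Hilbert--Schmidt. Hence $\one_{|c|\leq L}\mc K$ and the commutator $[\one_{c\leq0},T_0]$ are Hilbert--Schmidt. It follows that $\one_{c\leq0}(1-T_0)^{-1}+\one_{c>0}$ inverts $1-T$ modulo compact operators. So $1-T$ is Fredholm on $\mc H_\delta$.

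Let $\psi\in\mc H_\delta$ satisfy $T\psi=\psi$. Then
\[
(1-T_0)\psi=\mc K\psi-\one_{c>0}T_0\psi\in\mc H_\delta\cap\mc H_{-\delta}.
\]
Moving the contour of the inverse Laplace transform across $0$ gives $\psi=\alpha+\alpha'c+\psi'$, with constants $\alpha,\alpha'$ and $\psi'\in\mc H_{-\delta}$. If $\alpha'=0$, then $\psi''=\psi-\alpha\one_{c\leq0}$ lies in $L^2$, and
\[
|\psi|=|T^N\psi|\leq|\alpha|\,T^N1+T_0^N|\psi''|.
\]
The last term tends to $0$ in $L^2$. The first tends to $0$ pointwise, because $\mc A_1(\infty)=\infty$ by recurrence of $B$. So $\psi=0$. We conclude that the kernel of $1-T$ has dimension at most one.

For $0<p<\delta$ let $\psi_p=\Psi_p^{\mathrm L}/\|\Psi_p^{\mathrm L}\|_\delta$. Then $(1-T)\psi_p=(1-e^{4gp^2})\psi_p=O(p^2)$. Since $1-T$ has closed range, $\psi_p$ is within $O(p^2)$ of its kernel. As $\psi_p\geq0$, we get $\psi_p=\psi_0+O(p^2)$ for a fixed unit vector $\psi_0\geq0$. Moreover $\psi_0=T\psi_0$ is positive. To remove the dependence on $\delta$, normalize instead by $a(p)=\int_{-1\leq c\leq0}\Psi_p^{\mathrm L}\,dc\,d\mathsf P$.
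\end{proof}

\subsubsection{Arbitrary rank}
By the \emph{$i$-th wall} we mean the set of $(u,v)$ with $u_i=u_{i+1}$ which satisfy all the other inequalities defining $\mc S_n$.

\begin{proposition}\label{prop:wall}
Let $(u,v)$ lie on the $i$-th wall. There is a number $Z^\circ$ such that
\[
Z_n\big(u+2gp(\be_i-\be_{i+1}),v\big)=a(p)\big(Z^\circ+O(p^2)\big)\qquad\text{as }p\downarrow0.
\]
If $n=2$, then $Z^\circ>0$.
\end{proposition}
\begin{proof}
Here $k$ and $\lambda'$ are fixed, and $\lambda=\lambda^\perp+pe_i$ with $\lambda^\perp\perp e_i$. Thus $\sigma=\sigma(\lambda)=\sigma(\lambda^\perp)+4gp^2$. For $n=2$ the claim follows from~\eqref{eq:pairing} and Lemmas~\ref{lem:pairing} and~\ref{lem:rankone}.

Let $n\geq3$ and $I=\{i\}$. For a rank-one function $\psi$ put $\iota\psi=e^{-\ps{\lambda^\perp,c}}\psi(c_i,\ps{e_i,\varphi})$. Then $\Psi^I_\lambda=\iota\Psi_p^{\mathrm L}$. We have $\Psi_\lambda=\lim_Ne^{-\sigma N}P_N\one_I\Psi_\lambda^I$, and telescoping gives
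\begin{equation}\label{eq:wave}
\Psi_\lambda=\Big(\one_I-\sum_{N\geq0}e^{-\sigma(N+1)}P_N(\one_IP_1^I-P_1\one_I)\Big)\iota\Psi_p^{\mathrm L}.
\end{equation}
The map $\one_I\iota$ is bounded from $\mc H_\delta$ to $\mc H_{\nu_0}$, where $\nu_0=\lambda^\perp+\delta\bm e$. Next,
\[
\big|(\one_IP_1^I-P_1\one_I)\iota\psi\big|\lesssim e^{-\ps{\lambda^\perp,c}}\,\E_\varphi^{\lambda^\perp}\Big[|\psi|\big(\ps{e_i,c+B_1},\ps{e_i,\varphi_1}\big)D_1^I\Big].
\]
Split $\mathfrak a$ according to which of the $c_j$, $j\neq i$, is largest. By Lemma~\ref{lem:defect}, this operator is a sum over $j\neq i$ of bounded maps from $\mc H_\delta$ to $\mc H_{\nu_j}$, where $\nu_j=\nu_0-\eta e_j$.

Since $\ps{\lambda^\perp,e_j}>0$ for $j\neq i$, we can choose $\eta$ and then $\delta$ so small that $|\nu_j|<|\lambda^\perp|$. The series in~\eqref{eq:wave} then converges in operator norm, and it is analytic in $\sigma$ near $\sigma(\lambda^\perp)$. By Lemma~\ref{lem:rankone} we get $\Psi_\lambda=a(p)(\Psi^\circ+O(p^2))$ in $\mc H_{\nu_0}+\sum_{j\neq i}\mc H_{\nu_j}$, for some $\Psi^\circ$. For small $\delta$, Lemma~\ref{lem:pairing} allows us to insert this in~\eqref{eq:pairing}.
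\end{proof}

\section{Derivation of the structure constant}\label{sec:end}

We now combine Propositions~\ref{prop:shift},~\ref{prop:strip} and~\ref{prop:wall} to prove Theorem~\ref{thm:main}.

\subsection{Invariance in one direction}
Let $\partial=\partial_{u_1}-\partial_{v_1}$. We claim that $\partial R_n=0$ on $\mc S_n$.

Since $2g<1+g$, we can apply Proposition~\ref{prop:strip} with $a+a'>2g$ and with $J$ of length greater than $2g$. By Proposition~\ref{prop:shift}, the function $z\mapsto R_n(u+z\be_1,v-z\be_1)$ has period $2g$. It therefore extends to a periodic entire function. By the growth bound, its Fourier coefficient on $e^{\ii\pi mz/g}$ vanishes when $|m|>N:=2gC_1/\pi$. Thus
\[
\prod_{|m|\leq N}\Big(\partial-\frac{\ii\pi m}g\Big)R_n=0
\]
on a nonempty open subset of $\mc S_n$. By Lemma~\ref{lem:analytic} this holds on all of $\mc S_n$. So $R_n$ is a linear combination of the $e^{\ii\pi mz/g}$ on every line in this direction.

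Now apply Proposition~\ref{prop:strip} with $a,a',a''$ so small that $C_1k<\pi/g$. A nonconstant combination would grow at least like $e^{\pi|\Im z|/g}$ at one end of a vertical line, which the bound excludes. So $\partial R_n=0$ on a nonempty open set, and hence everywhere.

\subsection{The other directions}
Let $\mc L=\log R_n$ and $b(p)=a(p)/\Y(4gp)$. Consider the path of Proposition~\ref{prop:wall}. Along it $\mathfrak Z_n/\Y(4gp)$ is positive, analytic and even in $p$. Hence
\begin{equation}\label{eq:Rwall}
R_n=b(p)\big(R^\circ+O(p^2)\big)
\end{equation}
for some number $R^\circ$.

Suppose that $(\partial_{u_i}-\partial_{v_1})\mc L$ is constant on $\mc S_n$ for some $i<n$. We have just proved this for $i=1$. This direction is transversal to the $i$-th wall, so $\mc L$ extends analytically across that wall.

For $n=2$ we know that $R^\circ>0$. So~\eqref{eq:Rwall} shows that $b(p)=b_0(1+\varpi p+O(p^2))$, with $b_0>0$ and $\varpi\in\R$. The function $b$, and therefore $\varpi$, depends only on $g$.

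For general $n$, the function $R_n$ has a positive limit on the wall, so again $R^\circ>0$. Then~\eqref{eq:Rwall} gives
\begin{equation}\label{eq:normal}
2g(\partial_{u_i}-\partial_{u_{i+1}})\mc L=\varpi
\end{equation}
on the $i$-th wall. The left-hand side is annihilated by $\partial_{u_i}-\partial_{v_1}$. So~\eqref{eq:normal} holds on an open set, and by analyticity on all of $\mc S_n$. In particular $(\partial_{u_{i+1}}-\partial_{v_1})\mc L$ is constant. By induction~\eqref{eq:normal} holds for every $i$. By symmetry it also holds with $v$ in place of $u$.

We have $\partial\sum_js_j=0$ and $2g(\partial_{u_i}-\partial_{u_{i+1}})\sum_js_j=-1$, and likewise for $v$. These directions span the kernel of $dk$. Therefore
\[
R_n=e^{-\varpi\sum_js_j}\,r_n(k)
\]
for some continuous function $r_n$ on $(0,1+g)$.

\subsection{Lowering the rank}
Take a point of $\mc S_{n-1}$. Add coordinates $u_n\in(-v_{n-1},u_{n-1})$ and $v_n=-u_n+2gs_{n-1}$, and let $s_{n-1}\downarrow0$. The measures $\mc M_1,\dots,\mc M_{n-2}$ converge to those of the $\sln_{n-1}$ theory, and $|\mc M_{n-1}|^{-s_{n-1}}\to1$. By dominated convergence $s_{n-1}Z_n\to Z_{n-1}$.

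In $\mathfrak Z_n$, the factors $\Y(u_j-u_n)\Y(v_j-v_n)$ cancel in the limit against $\Y(u_j+v_n)\Y(u_n+v_j)$, for $j<n$. Moreover $2g\Y'(0)s_{n-1}/\Y(2gs_{n-1})\to1$. So $s_{n-1}\mathfrak Z_n\to\mathfrak Z_{n-1}$, and $r_n=r_{n-1}$. Since $Z_1=\mathfrak Z_1=1$, we conclude that $r_n=1$ for all $n$.

\subsection{The remaining constant}\label{sub:const}
It remains to show that $e^\varpi=\mathfrak c$. In the notation of Theorem~\ref{thm:A}, we have proved that
\[
\mathsf R(x):=\frac{Z_2(x)}{Z_2(-x)}=e^{\varpi x/2g}\frac{\Y(x)}{\Y(-x)},\qquad\text{so that}\qquad\frac{\mathsf R(x+2g)}{\mathsf R(x)}=e^\varpi\ell(x)\ell(-x-2g).
\]
By Theorem~\ref{thm:A} and~\eqref{eq:Gb}, the same ratio equals
\[
\frac{\pi b^{2-2g}\Gamma(g)}{\Gamma(1-g)}\cdot\frac{b^{2+2g}}{4\pi^2}\Gamma(x)\Gamma(x+g)\Gamma(-x-g)\Gamma(-x-2g)\cdot\big(-4\sin^2\pi(x+g)\big),
\]
where $b=\sqrt g$. By Euler's reflection formula this is $\mathfrak c\,\ell(x)\ell(-x-2g)$. Hence $e^\varpi=\mathfrak c$, and Theorem~\ref{thm:main} is proved.\qed

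In Corollary~\ref{cor:refl}, the coefficient of the $i$-th simple reflection is thus $\mu_i^{x/2g}\mathsf R(x)$ with $x=\frac\gamma2\ps{Q-\beta,e_i}$. This is the Liouville coefficient, as stated in the introduction.

\appendix
\section{Technical estimates}

We use the notation of Section~\ref{sec:BPZ}.

\subsection{Integrability of chains}
The point $z$ ranges over a compact subset of $\H$. For $\bm x\in\H^{n-1}$, where $x_j$ has colour $j$, put $d_0=d(z,x_1)$. For $1\leq j\leq n-2$ put
\[
d_j=d(x_j,x_{j+1}),\qquad\bar d_j=d(x_j,\bar x_{j+1})\geq d_j.
\]
Let $a_1=d(x_1,1)$ and $a_j=1$ for $j\geq2$. Define
\[
\Omega(\bm x)=\frac1{d_0^2}\prod_{j=1}^{n-2}\frac{a_j+d_j}{d_j^2}\geq1.
\]

\begin{lemma}\label{lem:density}
The measure $\ps{\prod_jN_j(d^2x_j)}$ has a density bounded by a function $\varrho$ with $\int\Omega\varrho\leq C$, uniformly in $z$. Moreover:
\begin{enumerate}
\item The bound holds uniformly in $T$ for the truncated measures of Lemma~\ref{lem:loop}. For fixed $T$ it holds uniformly in $\eps$ for the mollified measures, once all distances and heights are replaced by their maximum with $\eps$.
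\item The bound holds with an additional point $x_0$ of colour $1$, on the set where $|x_0-z|\leq\frac14\Im z$ and $|x_1-z|\geq\frac12\Im z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\H$ let $B_x=B(x,\frac12\Im x)$, and let $Y(x)$ be the average of $X$ on $\partial B_x$. The covariance of $Y(x)$ with $Y(x')$, and with $X(x')$, is
\begin{equation}\label{eq:cov}
-2\log|x-\bar x'|+2\log|x|_++2\log|x'|_++O(1).
\end{equation}
Write $\mc M_j^z(B_x)=e^{\Lambda_j(x)}m_j(x)$, where
\[
\Lambda_j(x)=\gamma\ps{e_j,Y(x)}+\log\big(\bar w_j(x)(\Im x)^{2+2g}\big).
\]
After rescaling, the law of $X-Y(x)$ on $B_x$ does not depend on $x$. So the negative moments of $m_j(x)$ are uniformly bounded. This remains true after a Girsanov shift by boundedly many variables $X(x')$ or $Y(x')$ with bounded coefficients. Indeed, we can restrict to a disc of comparable size in $B_x$ which stays away from $z$ and from these points, and there the shift of $X-Y(x)$ is bounded.

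Put $x_j^*=\ii|x_j|$, except that $x_1^*=1+\ii|x_1-1|$ when $|x_1-1|\leq\frac12$. Write $y_j=\Im x_j$ and $r_j=\Im x_j^*$. Since $g<1$, we can fix $p$ with
\[
\frac1{1+g}<p<\min\Big(1,\frac1{2g}\Big).
\]
Let $\eta>0$ be small. In~\eqref{eq:KPZ} we use
\[
|\mc M_j^z|^{-1-s_j}\leq\mc M_j^z(B_{x_j})^{-(1-p)}\,\mc M_j^z(B_{x_j^*})^{-(p-\eta)}\,\mc M_j^z(B_\ii)^{-(\eta+s_j)}.
\]
By Girsanov's theorem the factors $m_j$ cost only a constant, and a Gaussian expectation remains. By~\eqref{eq:cov}, $Y(\ii)$ has bounded covariance with all the other variables. Also by~\eqref{eq:cov}, we may replace $\mc M_j^z(d^2x_j)$ by $y_j^{-2}e^{\Lambda_j(x_j)}d^2x_j$, up to the short-distance factors. So the density is at most a constant times
\[
d_0^{2g}\prod_{j=1}^{n-2}\Big(\frac{d_j}{\bar d_j}\Big)^{2g}\;\prod_{j=1}^{n-1}y_j^{-2}\;\;\E\exp\sum_j\Big(p\big(\Lambda_j(x_j)-\Lambda_j(x_j^*)\big)+\eta\Lambda_j(x_j^*)\Big).
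\]

The covariance of $Y(x_j)-Y(x_j^*)$ with $Y(x')$ is $2\log\big(|x_j^*-\bar x'|/|x_j-\bar x'|\big)+O(1)$. It is bounded below. It is bounded when $x'=x_j^*$ or $x'\in\ii\R_+$. The expectation is therefore estimated as follows.
\begin{itemize}
\item The mean and variance of the $j$-th term in $p$ give $(y_j/r_j)^{\zeta_p}$.
\item The covariance of two consecutive such terms gives $(\bar d_j/(a_j+\bar d_j))^{4gp^2}$.
\item The covariances between the terms in $p$ and the terms in $\eta$ are bounded above, because $\ps{e_1,e_2}<0$.
\item The Seiberg bounds give $\E\Lambda_j(x_j^*)\leq C-c|\log r_j|$, while the variance is $O(1+|\log r_j|)$. So for small $\eta$ the terms in $\eta$ give $\prod_je^{-c'|\log r_j|}$ with $c'>0$.
\end{itemize}
Thus we may take
\[
\varrho\,d\bm x=C\,d_0^{2g}\prod_{j=1}^{n-2}\Big(\frac{d_j}{\bar d_j}\Big)^{2g}\Big(\frac{\bar d_j}{a_j+\bar d_j}\Big)^{4gp^2}\prod_{j=1}^{n-1}\mathsf m_j(dx_j),
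\]
where $\mathsf m_j(dx_j)=(y_j/r_j)^{\zeta_p}e^{-c'|\log r_j|}\,y_j^{-2}d^2x_j$.

Since $\zeta_p>1$, the measures $\mathsf m_j$ are finite. For the same reason, uniformly in $x_j$,
\[
\int_{\bar d_j\asymp\delta}(d_j/\bar d_j)^{2g-2}\,\mathsf m_{j+1}(dx_{j+1})\lesssim\delta^{\zeta_p}.
\]
We integrate $\Omega\varrho$ over $x_{n-1},\dots,x_2$ in this order. Each integral is bounded by a constant times the dyadic sum
\[
\sum_{\delta\leq1}\Big(\frac\delta{a_j+\delta}\Big)^{2p(1+g)-2}(a_j+\delta)^{\zeta_p-1}.
\]
Both exponents are positive, so this sum is bounded uniformly in $a_j\in(0,1]$. The last integral, $\int d_0^{2g-2}\,d\mathsf m_1$, is finite.

For (1), each disc used above meets the truncated domain in a set containing a disc of comparable size. For the mollified field use $B_{x+\ii\eps}$ in place of $B_x$; the covariances are then cut off at distance $\eps$. For (2), put the additional negative power on $B_\ii$. On the stated set, the additional factors created by $x_0$ are bounded above.
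\end{proof}

Now let $\bm x,\bm x'\in\H^{n-1}$ differ in at most one coordinate, and let $d_j'$, $a_j'$ be the quantities attached to $\bm x'$. Put $\mc P=\prod_{j\neq1}(d_jd_j')^{-1}$, the product being over $0\leq j\leq n-2$. If $n=2$ we set $d_1=d_1'=1$.

\begin{lemma}\label{lem:types}
The following functions are integrable, uniformly in $z$, against the measure $\ps{\prod N}$ with one factor for each distinct point of $\bm x$ and $\bm x'$:
\begin{itemize}
\item[(I)] $\mc P\cdot\big(1+d(y,1)/(d_1d_1')\big)$, where $y$ is a common point of $\bm x$ and $\bm x'$ of colour $1$ or $2$;
\item[(II)] $\mc P/d_1$, provided that $\bm x$ and $\bm x'$ differ at most in colour $1$.
\end{itemize}
\end{lemma}

By~\eqref{eq:KPZ}, adding a point on which a kernel does not depend multiplies its integral by a positive constant. So the lemma also covers kernels in which some colours are missing. Reflecting points into $\H$ can only decrease distances, so it covers conjugate points as well.

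\begin{proof}
In case (I) we have $d(y,1)\leq a_1+d_1$ and $d(y,1)\leq a_1'+d_1'$. By the arithmetic-geometric mean inequality, the function is $O(\Omega(\bm x)+\Omega(\bm x'))$.

In case (II) the function is $O(\Omega(\bm x))$ if $x_1'=x_1$ or if $|x_1'-z|\geq\frac14\Im z$. If $|x_1-z|\leq\frac12\Im z$, then $a_1\asymp1$, and we use $(d_0d_1d_0')^{-1}\leq(d_0d_1)^{-2}+(d_0')^{-2}$. In the remaining case the function is at most $\Omega(\bm x)/d_0'$, and Lemma~\ref{lem:density}(2) applies with $x_0=x_1'$.
\end{proof}

\subsection{The degenerate field near the boundary}

\begin{lemma}\label{lem:boundary}
Let $t\in\R\setminus\{0,1\}$ and $\alpha<\min(2+2g,3)$. As $\theta\to0$ with $te^{\ii\theta}\in\H$,
\[
F(te^{2\ii\theta})-4F(te^{\ii\theta})+3F(t)=O(|\theta|^\alpha).
\]
In particular this quantity is $o(|\theta|^{1+2g})$.
\end{lemma}

\begin{proof}
For $z=te^{\ii\theta}$ we have $|\mc M_1^z|=I_\theta:=\int\mathsf a_\theta\,d\bar{\mc M}_1$, where
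\[
\mathsf a_\theta(x)=\big|(x-t)^2+2tx(1-\cos\theta)\big|^{2g}\,|x|_+^{-4g}.
\]
Put $\delta(x)=\min(1,\max(|x-t|,|\theta|))$. Taylor's formula gives
\[
|\mathsf a_\theta-\mathsf a_0|\lesssim(\theta/\delta)^2\delta^{4g},\qquad|\mathsf a_{2\theta}-4\mathsf a_\theta+3\mathsf a_0|\lesssim(\theta/\delta)^4\delta^{4g}.
\]
Let $I=\int\delta^{4g}d\bar{\mc M}_1$ and $I'=\int(\theta/\delta)^4\delta^{4g}d\bar{\mc M}_1$. Let $I_*$ be the mass of a fixed disc away from $t$. Then $I_*\lesssim I_\theta\lesssim I\lesssim I_0+I'$. By the Cauchy--Schwarz inequality, $(I_\theta-I_0)^2\lesssim II'$.

We claim that
\[
\big|I_{2\theta}^{-s_1}-4I_\theta^{-s_1}+3I_0^{-s_1}\big|\lesssim I_*^{-s_1}\,I'/I.
\]
If $I'/I$ is below a small constant, this follows from a second-order expansion at $I_0$. Otherwise it is immediate. Splitting into dyadic annuli around $t$ gives
\[
\frac{I'}I\lesssim\theta^4+\sum_{|\theta|\leq\delta\leq1}\Big(\frac\theta\delta\Big)^4\min\Big(1,\frac{\delta^{4g}M_1(B(t,\delta)\cap\H)}{I_*}\Big).
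\]
Multiply by $I_*^{-s_1}\prod_{i\geq2}|\mc M_i^z|^{-s_i}$ and take expectations. We use H\"older's inequality, the negative moments and~\eqref{eq:moment}. The term of scale $\delta$ is then $O((\theta/\delta)^4\delta^\alpha)$ for any $\alpha<4gp+\zeta_p$. As $p\uparrow\min(1,\frac1{2g})$ this threshold tends to $\min(2+2g,3)$. Since $\alpha<4$, the sum is $O(|\theta|^\alpha)$.
\end{proof}

\end{document}
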